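\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{algorithm}
\usepackage{algpseudocode}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\poly}{\operatorname{poly}}
\newcommand{\out}{\operatorname{out}}
\newcommand{\sk}{\operatorname{sk}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\Rcal}{\mathcal{R}}
\newcommand{\Tcal}{\mathcal{T}}

\title{Deterministic Fault-Tolerant Labeling Schemes\\for Minimum Cuts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A \emph{fault-tolerant minimum cut labeling scheme} with threshold $k$ gives a short label to every vertex and edge of an undirected graph $G$. From the labels of two vertices $s,t$ and of a set $F$ of failed edges, and from nothing else, one must recover the size of a minimum $s$-$t$ cut in $G-F$ or report that it is at least $k$. Short labels were known for $k=1$, which is plain connectivity, and for $F=\emptyset$.

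We give a scheme with labels of $\poly(k,\log n)$ bits for every $k$ and for \emph{any number} of failed edges. It is deterministic, its preprocessing and queries take polynomial time, and it also lists the edges of a minimum cut. A polynomial dependence on $k$ is necessary already for two failures. We further show that labels of $\poly(f,k,\log n)$ bits exist for vertex cuts under $f$ vertex failures.

The edge scheme extends the idea of Long, Pettie, and Saranurak \cite{LPS26} that an edge can afford to record all the cycles through it in a family of low congestion. We construct a family that lets the failed edges name the surviving edges of a minimum cut.
\end{abstract}

\newpage

\section{Introduction}

A \emph{fault-tolerant minimum cut labeling scheme} splits the information about the small cuts of a graph among its vertices and edges. Its input is an undirected graph $G=(V,E)$ and a threshold $k$, and it outputs a binary string $L(x)$ for each $x\in V\cup E$. A query names two vertices $s,t$ and a set $F$ of failed edges. The answer is $\min\{k,\lambda_{G-F}(s,t)\}$, where $\lambda_{G-F}(s,t)$ is the size of a minimum $s$-$t$ cut in $G-F$, or equivalently the largest number of edge-disjoint $s$-$t$ paths that avoid $F$. The query algorithm receives the labels of $s$, $t$ and the members of $F$, and has no access to $G$. The goal is to minimize the length of the longest label. We write $f$ for an upper bound on $|F|$ when one is imposed.

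\paragraph{Labeling Schemes.} Two special cases are well understood. The first has no failures. Katz, Katz, Korman, and Peleg \cite{KKKP04} showed that $O(\log^2 n)$ bits determine $\lambda_G(s,t)$. For vertex connectivity up to $k$, the optimal label size is $\widetilde{\Theta}(k)$ \cite{IN12,PSY22}.

The second case is $k=1$. Dory and Parter \cite{DP21} gave randomized connectivity labels of $O(\log^3 n)$ bits for any number of edge failures. Deterministic labels went from $\widetilde O(f^2)$ bits \cite{IEWM23} to $\widetilde O(\sqrt f)$ bits \cite{LPS25}, and recently Long, Pettie, and Saranurak \cite{LPS26} reached $O(\log^2 n)$ bits using Knauer's sparse cycle bases \cite{Kna26}. Under vertex failures, $\poly(f,\log n)$ bits suffice and $\Omega(f)$ bits are necessary \cite{PPP24,LPS25,Lon26}. This line of work has been extended to approximate distances \cite{DP21,HLRS26,Lon26}. To our knowledge it has not been extended to any threshold $k\ge 2$.

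\paragraph{Centralized Data Structures.} Minimum cuts under failures have mostly been studied with a shared memory. Baswana and Pandey \cite{BP22} gave an all-pairs oracle for one failure and asked for a compact structure that handles two or more. There are also oracles for a fixed source \cite{BPP26}, for a fixed pair under two failures \cite{BBP22}, and for a fixed pair under more failures in space exponential in the cut size \cite{ACPPS25}. The dynamic algorithm of Jin and Sun \cite{JS21} handles all pairs and any number of failures in $n^{o(1)}$ time per operation when $k=(\log n)^{o(1)}$.

Their algorithm maintains a \emph{mimicking network}, a small graph that preserves the cuts of size at most $k$ between terminals. For a terminal set $T$, such networks with $|T|\poly(k,\log n)$ edges exist \cite{CDK21,Liu20}. However, the edges to keep are chosen by inspecting $G$ together with the whole of $T$, whereas a label must be written before the rest of the query is known. This leaves the following labeling form of the question of Baswana and Pandey.

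\begin{center}
\textit{Can minimum cuts of size up to $k$ be computed under many failures}\\
\textit{from labels of $\poly(f,k,\log n)$ bits, or even $\poly(k,\log n)$ bits?}
\end{center}

\paragraph{Our Results.} We obtain the stronger of the two bounds. Theorem~\ref{thm:edge} gives deterministic labels of $\poly(k,\log n)$ bits for any number of edge failures, with polynomial preprocessing and query time. The same labels give the edge connectivity of $G-F$, up to $k$, from the failed edges alone. They also yield $(1+\varepsilon)$-approximate minimum cut values of any magnitude from $\poly(f/\varepsilon,\log n)$ bits. Exact answers require $\Omega(\sqrt k)$ bits even when $f=2$ (Theorem~\ref{thm:lower}), so the label size is optimal up to a polynomial. Our exponents are large, and we have not tried to reduce them.

For vertex cuts under vertex failures, the dependence on $f$ cannot be removed. Theorem~\ref{thm:vertex} shows, by a separate algebraic argument, that $\poly(f,k,\log n)$ bits suffice. That theorem bounds only the label size, as its query algorithm uses exhaustive search.

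Our starting point is the idea behind \cite{LPS26}: if a family of cycles has low congestion, then every edge can store something about every cycle through it. Suppose that $e$ is the only surviving edge of some cut. A cycle through $e$ crosses the cut a second time, so it contains a failed edge, and the label of that edge can name $e$. When $k$ edges of the cut survive, the cycle may return through another survivor. We therefore give each edge a whole bundle of closed walks through it, which we call its \emph{guard}. If a guard avoids the query, then any small cut through its edge can be made smaller. Together the guards have low congestion, and as in \cite{LPS26} we achieve this by multiplicative weights. The guards play the role of a robust low-congestion cycle cover \cite{PY19}, and need not form a basis.

\section{Preliminaries}

Graphs are undirected and loopless and may have parallel edges. The input has $n\ge2$ vertices and $m=\poly(n)$ edges. We assume that it is connected, since a label can name its component, and that $1\le k\le m$.

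\paragraph{Cuts.} For a vertex set $S$, we write $\bar S$ for its complement, $\delta(S)$ for the set of edges between $S$ and $\bar S$, and $d(S)=|\delta(S)|$. The set $S$ \emph{separates} two vertices if it contains exactly one of them. For disjoint sets $X,Y$, let $e(X,Y)$ count the edges between them. Let $N[X]$ consist of $X$ and its neighbors.

\paragraph{Connectivity Labels.} We use the main theorem of \cite{LPS26} as a subroutine. It extends to parallel edges by subdividing them.

\begin{fact}[\cite{LPS26}]\label{fact:conn}
One can compute in deterministic polynomial time labels $L_0$ of $O(\log^2 n)$ bits such that, for all $u,v\in V$ and $Z\subseteq E$, the labels of $u$, $v$ and $Z$ determine whether $u$ and $v$ are connected in $G-Z$. A query takes $\poly(|Z|,\log n)$ time.
\end{fact}

\paragraph{Cut Hierarchies and Oblivious Routing.} The next fact is the cut form of a tree flow sparsifier: $\Lcal_S$ is a minimum cut between $S$ and $\bar S$ in the tree.

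\begin{fact}[\cite{BKR03,HHR03}]\label{fact:tree}
For some $\gamma=\poly(\log n)$, one can compute in deterministic polynomial time a laminar family $\Lcal$ of vertex sets, called \emph{clusters}, with the following properties. It contains $V$ and all singletons, and each vertex lies in $O(\log n)$ clusters. For every $S\subseteq V$ there is $\Lcal_S\subseteq\Lcal\setminus\{V\}$ such that $\sum_{C\in\Lcal_S}d(C)\le\gamma\, d(S)$ and every pair separated by $S$ is separated by a member of $\Lcal_S$.
\end{fact}

Combining R\"acke's oblivious routing with the multicommodity flow-cut gap gives the following.

\begin{fact}[\cite{Rac08,LLR95,AR98}]\label{fact:routing}
There is an integer $\rho=O(\log^2 n)$ such that every connected graph on at most $n$ vertices has distributions $\Rcal_{xy}$ on simple $x$-$y$ paths with the following property. Consider weighted vertex pairs such that every set $X$ separates pairs of total weight at most $c\cdot d(X)$. If each pair $(x,y)$ is routed according to $\Rcal_{xy}$, then the expected weight on each edge is at most $\rho c$.
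\end{fact}

\paragraph{Cut Covering.} Kratsch and Wahlstr\"om proved the next fact with a set of size $O(b^3)$ and a randomized algorithm. Koana and Kumabe derandomized the lemma, which we need only to make our preprocessing deterministic.

\begin{fact}[\cite{KW20,KK26}]\label{fact:cover}
Given a graph with $b$ terminals, one can compute in deterministic polynomial time a set of $\poly(b)$ vertices that contains a minimum $A$-$B$ vertex cut for all sets $A,B$ of terminals. Here a cut may contain terminals.
\end{fact}

\section{The Labeling Scheme}\label{sect:scheme}

This section proves our main result.

\begin{theorem}\label{thm:edge}
Given a graph $G=(V,E)$ and a threshold $k$, one can compute labels $L:V\cup E\to\{0,1\}^{\poly(k,\log n)}$ such that, for all distinct $s,t\in V$ and all $F\subseteq E$, the labels of $s$, $t$ and $F$ determine
\begin{itemize}
\item the value $\min\{k,\lambda_{G-F}(s,t)\}$, and
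\item the edges of a minimum $s$-$t$ cut of $G-F$, if that value is less than $k$.
\end{itemize}
The scheme is deterministic. Preprocessing takes polynomial time and a query takes $\poly(|F|,k,\log n)$ time.
\end{theorem}

The proof rests on a structural theorem. It says that every vertex can choose a few edges in advance, so that for every terminal set the edges chosen by the terminals contain all the minimum cuts we need. By analogy with hub labels for distances, we call them \emph{hub sets}. We write $Z(T)=\bigcup_{v\in T}Z(v)$.

\begin{theorem}\label{thm:hubs}
Given a connected graph $G=(V,E)$ of maximum degree $\Delta$ and a threshold $k$, one can compute in deterministic polynomial time sets $Z(v)\subseteq E$ of size $\poly(k,\Delta,\log n)$, one for each $v\in V$, with the following property. Let $S,T\subseteq V$ be such that all but at most $k$ edges of $\delta(S)$ have both ends in $T$. Then some $S^*\subseteq V$ satisfies
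\[
S^*\cap T=S\cap T,\qquad d(S^*)\le d(S),\qquad \delta(S^*)\subseteq Z(T).
\]
\end{theorem}

The theorem puts no bound on $d(S)$ itself, and this is why the labels do not depend on the number of failures. It is proved in Section~\ref{sect:hubs}. Here we use it to reduce a query to a small contracted graph (Section~\ref{sect:contract}), and then show how to recover that graph from labels (Section~\ref{sect:labels}).

\subsection{Queries as Contractions}\label{sect:contract}

We first reduce the degree. Replace each vertex $v$ by a path of $\deg(v)$ copies, with $k$ parallel edges between consecutive copies, and attach each original edge at $v$ to its own copy. Identify $v$ with its first copy. The resulting graph $G'$ has maximum degree at most $2k+1$. A cut of $G'-F$ with fewer than $k$ edges splits none of these paths, so such cuts correspond exactly to the cuts of $G-F$ with fewer than $k$ edges.

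Apply Theorem~\ref{thm:hubs} to $G'$, and add to each $Z(x)$ the edges incident to $x$. For a query $\langle s,t,F\rangle$, let $T$ consist of $s$, $t$ and the ends in $G'$ of the edges of $F$. Then $F\subseteq Z(T)$. Let $G_T$ be obtained from $G'$ by contracting every edge outside $Z(T)$. If this merges $s$ and $t$, we set $\lambda_{G_T-F}(s,t)=\infty$.

\begin{claim}\label{claim:contract}
$\min\{k,\lambda_{G_T-F}(s,t)\}=\min\{k,\lambda_{G-F}(s,t)\}$.
\end{claim}
\begin{proof}
Every cut of $G_T-F$ is a cut of $G'-F$ with the same edges, so the left side is at least the right side. Conversely, let $S$ separate $s$ and $t$ in $G'$ with $|\delta(S)\setminus F|<k$. The edges of $F$ have both ends in $T$, so Theorem~\ref{thm:hubs} provides a set $S^*$. Since $S^*$ agrees with $S$ on $T$, it separates $s$ and $t$ and cuts the same edges of $F$. Hence $|\delta(S^*)\setminus F|\le|\delta(S)\setminus F|$. No edge of $\delta(S^*)$ is contracted, so $S^*$ is also a cut of $G_T$.
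\end{proof}

\subsection{The Labels}\label{sect:labels}

Compute the labels $L_0$ of Fact~\ref{fact:conn} for $G'$. The \emph{record} of a vertex $x$ of $G'$ holds $L_0(x)$ and, for each edge $e\in Z(x)$, its identifier, the label $L_0(e)$, and the $L_0$-labels of its two ends. For a vertex $v$ of $G$, let $L(v)$ be its record. For an edge $e$ of $G$, let $L(e)$ hold its identifier and the records of its two ends in $G'$.

\paragraph{Recover $G_T$.} The labels of a query contain the records of all of $T$, and hence the $L_0$-labels of all edges of $Z(T)$. The vertices of $G_T$ are the components of $G'-Z(T)$. Each of them contains an end of an edge of $Z(T)$, because $G'$ is connected. We run the query algorithm of Fact~\ref{fact:conn} with \emph{all of $Z(T)$} as the failed set, and so group these ends, together with $s$ and $t$, into components. This gives $G_T$. We then delete $F$ and compute a minimum $s$-$t$ cut.

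\paragraph{Analysis.} The value is correct by Claim~\ref{claim:contract}. If it is less than $k$, the cut found is a cut of $G'-F$ with fewer than $k$ edges, and so it is a minimum $s$-$t$ cut of $G-F$. A label has at most two records of $\poly(k,\log n)$ bits each. Preprocessing is deterministic and polynomial. A query takes time polynomial in $|Z(T)|\le(2|F|+2)\poly(k,\log n)$ and $\log n$. This proves Theorem~\ref{thm:edge}.

\subsection{Extensions and a Lower Bound}

\paragraph{Global Minimum Cuts.} Let $\lambda(\cdot)$ denote edge connectivity, and add $\lambda(G)$ to each label. Given $F\neq\emptyset$, let $T$ be the set of ends of $F$. A cut that splits $T$ is handled as in Claim~\ref{claim:contract}. A cut that does not split $T$ contains no failed edge. Hence $\min\{k,\lambda(G-F)\}=\min\{k,\lambda(G),\lambda(G_T-F)\}$, which the labels of $F$ determine.

\paragraph{Large Cuts.} Suppose that $|F|\le f$. Take $k=\lceil f/\varepsilon\rceil$ and add the labels of \cite{KKKP04} for $\lambda_G(s,t)$. Either we learn $\lambda_{G-F}(s,t)$ exactly, or it is at least $f/\varepsilon$. In the second case
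\[
\lambda_{G-F}(s,t)\le\lambda_G(s,t)\le\lambda_{G-F}(s,t)+f\le(1+\varepsilon)\lambda_{G-F}(s,t).
\]
Thus $\poly(f/\varepsilon,\log n)$ bits give a $(1+\varepsilon)$-approximation for every query.

\paragraph{The Dependence on $k$.} The following bound uses the observation of \cite{BBP22} that two failures can test reachability in the residual graph of a maximum flow.

\begin{theorem}\label{thm:lower}
Labels that determine $\min\{k,\lambda_{G-F}(s,t)\}$ for all $F$ with $|F|=2$ need $\Omega(\sqrt k)$ bits on some graph with $O(\sqrt k)$ vertices.
\end{theorem}
\begin{proof}
Let $M\subseteq U\times W$ be a bipartite graph with $|U|=|W|=\lfloor\sqrt k\rfloor$ and no isolated vertex. There are $2^{\Omega(k)}$ choices of $M$. Join $s$ to each $u\in U$ by $\deg_M(u)$ edges, and $t$ to each $w\in W$ by $\deg_M(w)$ edges. Let $F$ consist of one edge $su$ and one edge $wt$. If $uw\in M$, the other edges of $M$ give $|M|-1$ edge-disjoint $s$-$t$ paths. If $uw\notin M$, the set $\{s,w\}\cup(U\setminus\{u\})$ cuts
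\[
(\deg_M(u)-1)+(|M|-\deg_M(u)-\deg_M(w))+(\deg_M(w)-1)=|M|-2
\]
surviving edges. So the number $|M|\le k$ and $2|U|+2$ labels determine $M$.
\end{proof}

\section{Constructing Hub Sets}\label{sect:hubs}

We prove Theorem~\ref{thm:hubs} in three steps.
\begin{enumerate}
\item We grow a small ball around each vertex by a flow diffusion. If a locally optimal cut passes next to the center, a $1/(2k)$ fraction of the diffused mass stays on the side of the center. Moreover, each vertex lies in few balls. See Section~\ref{sect:diffusion}.
\item For each edge $uv$, we join the balls of $u$ and $v$ by many paths, which close up into walks through $uv$. These form the guard of the edge. If the graph has no small cut with two large sides, multiplicative weight updates (MWU) make the paths hard to block and keep their congestion low. See Section~\ref{sect:guards}.
\item We decompose a general graph into pieces of this kind. The hub set of a vertex consists of the edges whose guards contain one of a few representatives of that vertex. See Section~\ref{sect:general}.
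\end{enumerate}

\subsection{Balls with Low Overlap}\label{sect:diffusion}

Let $H$ be a connected graph of maximum degree at most $D$, and let $Q$ be an integer with $D<Q<|V(H)|$. A \emph{flow} $g$ gives a real value to each oriented edge, with $g(xy)=-g(yx)$. We write $\out_g(x)$ for the net flow out of $x$, and $g(X,Y)$ for the net flow on the edges from $X$ to $Y$.

A \emph{diffusion of mass $Q$ from $v$} consists of a flow $g$ and a \emph{pressure} $p:V(H)\to\mathbb R_{\ge0}$ that satisfy two conditions.
\begin{description}
\item[(D1)] Every oriented edge $xy$ has $g(xy)\le p(x)$, with equality if $p(x)>p(y)$.
\item[(D2)] Every vertex $x$ \emph{absorbs} an amount $Q\cdot\mathbf 1[x=v]-\out_g(x)\in[0,1]$, which equals $1$ if $p(x)>0$.
\end{description}
This rule is a relative of capacity releasing diffusion \cite{WFHMR17} and $p$-norm flow diffusion \cite{FWY20}, and a discrete analog of weak inverse mean curvature flow \cite{HI01}. We prove all the properties we use.

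\begin{lemma}\label{lemma:exist}
A diffusion of mass $Q$ from $v$ exists and can be computed in polynomial time.
\end{lemma}
\begin{proof}
We maintain an induced subgraph $H'$ and supplies $c\ge 0$ on it. Initially $H'=H$ and the only supply is $Q$ at $v$. Let $\theta\ge0$ be the least edge capacity with which the supplies can be routed in $H'$ so that each vertex absorbs an amount in $[0,1]$. Initially $\theta$ is finite, since $H$ is connected and $Q<|V(H)|$. By the max-flow min-cut theorem, $\theta$ is least subject to
\[
c(X)\le|X|+\theta\, d_{H'}(X)\qquad\text{for all }X\subseteq V(H').
\]
If $\theta=0$, set $p=0$ and $g=0$ on $H'$ and stop.

Otherwise equality holds for some $X$ with $d_{H'}(X)>0$. Take a feasible routing. It must fill every vertex of $X$ and send $\theta$ along every edge leaving $X$. Set $p=\theta$ on $X$, and fix $g$ to be this routing on all edges of $H'$ that touch $X$. Delete $X$, add the flow that left it to the supplies of its neighbors, and repeat.

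The rest of the routing shows that the next value of $\theta$ is no larger. Hence (D1) and (D2) hold. There are fewer than $|V(H)|$ deletions. Each needs one parametric minimum cut computation and multiplies the common denominator of the supplies by at most $|E(H)|$.
\end{proof}

Fix one diffusion $(p,g)$ from each vertex $v$. Its \emph{ball} is $B_v=\{x:p(x)\ge1\}$. We record some simple properties.
\begin{itemize}
\item At most $Q$ vertices have positive pressure, since the total absorption is $Q$.
\item For $\theta>0$, each component of the subgraph induced by $\{p\ge\theta\}$ absorbs mass and receives none from outside, so it contains $v$. Hence $p$ is largest at $v$ and $H[B_v]$ is connected.
\item We have $1\le p(v)\le Q$. The lower bound follows from $D<Q\le1+Dp(v)$. For the upper bound, some edge leaves the set of vertices of largest pressure, and all such edges carry $p(v)$.
\end{itemize}
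Stopping the mass as soon as it leaves the ball gives a probability distribution $\pi_v$ on $N[B_v]$:
\[
\pi_v(x)=\frac1Q\quad\text{for }x\in B_v,\qquad \pi_v(y)=\frac{g(B_v,\{y\})}{Q}\quad\text{for }y\notin B_v.
\]
A vertex $y\in N[B_v]\setminus B_v$ absorbs at most $1$, and it sends less than $1$ along each of its at most $D-1$ edges to vertices outside $B_v$. Therefore $\pi_v\le D/Q$ everywhere.

\begin{lemma}[Spreading]\label{lemma:spread}
Let $v\in S\subseteq V(H)$, and suppose that
\begin{enumerate}
\item some edge of $\delta(S)$ is incident to $v$, and at most $k$ edges of $\delta(S)$ touch $B_v$;
\item $d(S\setminus X)\ge d(S)$ for every $X\subseteq S\cap B_v$.
\end{enumerate}
Then $\pi_v(S)\ge1/(2k)$.
\end{lemma}
\begin{proof}
Let $\theta_1>\dots>\theta_h\ge1$ be the values of $p$ on $S\cap B_v$. Define
\[
X_i=\{x\in S:p(x)\ge\theta_i\},\qquad \ell_i=e(X_i,\bar S),\qquad \Phi_i=Q-g(X_i,\bar S),
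\]
with $X_0=\emptyset$, $\ell_0=0$ and $\Phi_0=Q$. Since $v\in X_1$, the first assumption gives $1\le\ell_1\le\dots\le\ell_h\le k$. The second gives $e(X_i,S\setminus X_i)\ge\ell_i$. By (D1), each edge from $X_i$ to $S\setminus X_i$ carries at least $\theta_i$. So for $i\ge1$, conservation of mass in $X_i$ gives
\begin{equation}\label{eq:mass}
\Phi_i=|X_i|+g(X_i,S\setminus X_i)\ge\theta_i\ell_i.
\end{equation}
Each of the $\ell_i-\ell_{i-1}$ edges from $X_i\setminus X_{i-1}$ to $\bar S$ carries at most $\theta_i$. Hence
\[
\Phi_{i-1}\le\Phi_i+\theta_i(\ell_i-\ell_{i-1})\le\Bigl(2-\frac{\ell_{i-1}}{\ell_i}\Bigr)\Phi_i.
\]
The factor is $2$ for $i=1$. For $i>1$ it is at most $\ell_i/\ell_{i-1}$, because $2-z\le1/z$ for $z>0$. The product telescopes, and $Q\le2k\Phi_h$. Finally $X_h=S\cap B_v$, and all flow on $\delta(B_v)$ is directed outward, so \eqref{eq:mass} gives $\Phi_h\le Q\pi_v(S)$.
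\end{proof}

A bound on the size of the balls does not by itself limit how many of them contain a given vertex. For that we show that diffusion is roughly symmetric: if $v$ reaches $a$, then $a$ reaches $v$ with polynomially more mass.

\begin{lemma}[Overlap]\label{lemma:overlap}
Every vertex lies in at most $Q':=64Q^9$ of the balls $B_v$.
\end{lemma}
\begin{proof}
We may assume that $|V(H)|>Q'$. Fix a vertex $a$ and a diffusion $(p',g')$ of mass $Q'$ from $a$. At most $Q'$ vertices have $p'>0$, so it suffices to show that $a\in B_v$ implies $p'(v)>0$. Let $(p,g)$ be the diffusion that defines $B_v$, and put
\[
r=\max\{1,p'\}^{1/3},\qquad \phi=pr,\qquad \psi=\frac{p^2}{2r^2}.
\]
Note that (D1) holds for $g'$ with $r^3$ in place of $p'$. We claim that every edge $xy$ satisfies
\begin{equation}\label{eq:edge}
g(xy)\bigl(\phi(x)-\phi(y)\bigr)\ \ge\ g'(xy)\bigl(\psi(x)-\psi(y)\bigr).
\end{equation}
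Neither side depends on the orientation. Write $p_x=p(x)$ and so on, and orient the edge so that $p_x\ge p_y$, with $r_x\le r_y$ if $p_x=p_y$.

\medskip
\noindent\underline{Case 1.} Suppose $r_x<r_y$. If $p_x>p_y$, the left side is $p_x(p_xr_x-p_yr_y)$. If $p_x=p_y$, then $|g(xy)|\le p_x$. Either way the left side is at least $-p_x^2(r_y-r_x)$. Since $g'(xy)=-r_y^3$, the right side is at most
\[
-\frac{p_x^2r_y^3}{2}\Bigl(\frac1{r_x^2}-\frac1{r_y^2}\Bigr)
=-p_x^2(r_y-r_x)\cdot\frac{r_y(r_y+r_x)}{2r_x^2}\le-p_x^2(r_y-r_x).
\]

\noindent\underline{Case 2.} Suppose $r_x\ge r_y$. If $p_x=p_y$, then $r_x=r_y$ and both sides vanish. Otherwise $g(xy)=p_x$, and the left side is at least $r_xp_x(p_x-p_y)$. We have $g'(xy)\le r_x^3$, with equality unless $r_x=r_y$. In both situations the right side is at most
\[
\frac{r_x(p_x^2-p_y^2)}{2}\le r_xp_x(p_x-p_y).
\]

Summing \eqref{eq:edge} over all edges gives $\sum_x\phi(x)\out_g(x)\ge\sum_x\psi(x)\out_{g'}(x)$. By (D2), the left sum is at most $Q\phi(v)\le Q^2r(v)$, and the right sum is at least $Q'\psi(a)-\sum_x\psi(x)$. From $p(a)\ge1$ and $r(a)^3\le Q'$ we get $Q'\psi(a)\ge (Q')^{1/3}/2=2Q^3$. Also $\sum_x\psi(x)\le Q^3/2$, because $p\le Q$ and at most $Q$ vertices have $p>0$. Thus $r(v)\ge3Q/2>1$, and so $p'(v)>0$.
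\end{proof}

\subsection{Sparse Guards via MWU}\label{sect:guards}

With $\rho$ as in Fact~\ref{fact:routing}, fix
\[
\eta=\lceil4\rho\log_2(2m)\rceil\qquad\text{and}\qquad K=8k^3\eta.
\]
A graph is \emph{$(q,K)$-unbreakable} if every cut with fewer than $K$ edges has a side with at most $q$ vertices. It matters later that $K$ depends on neither $q$ nor the degree.

\begin{lemma}\label{lemma:guards}
Let $H$ be a connected $(q,K)$-unbreakable graph with at most $n$ vertices, at most $m$ edges, and maximum degree at most $D$, where $q,D\ge1$. One can compute in deterministic polynomial time a \emph{guard} $\Gamma(e)\subseteq V(H)$ for each edge $e$, containing both ends of $e$, such that the following hold.
\begin{description}
\item[(G1)] Every vertex lies in at most $\poly(D,q,K)$ guards.
\item[(G2)] Suppose that $e\in\delta(S)$ and that at most $k$ edges of $\delta(S)$ have both ends in $\Gamma(e)$. Then some $X$ with $N[X]\subseteq\Gamma(e)$ satisfies $d(S\triangle X)<d(S)$.
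\end{description}
\end{lemma}

Put $Q=2DqK$. If $|V(H)|\le Q$, take $\Gamma(e)=V(H)$. Then there are at most $DQ$ guards, and $X=S$ satisfies (G2). From now on assume that $|V(H)|>Q$, and take the balls $B_v$ and distributions $\pi_v$ of Section~\ref{sect:diffusion}.

\paragraph{Requests.} Orient each edge arbitrarily. An edge $e=uv$ makes a \emph{request} $(e,x,y)$ for every $x\in N[B_u]$ and $y\in N[B_v]$, with \emph{weight} $\pi_u(x)\pi_v(y)\le D/Q\le1/K$. We will serve this request by an $x$-$y$ path. Together with $e$ and paths through the two balls, it forms a closed walk through $e$.

\begin{claim}\label{claim:cuts}
Let $\Lambda=D(D+1)^3Q^2Q'$. Every $X\subseteq V(H)$ separates the pair $x,y$ of at most $\Lambda\, d(X)$ requests. For each edge $e$, the requests of $e$ that $X$ separates have total weight at most $d(X)/K$.
\end{claim}
\begin{proof}
For $e=uv$, the set $U_e=N[B_u]\cup N[B_v]$ induces a connected subgraph. If $X$ separates a request of $e$, then $U_e$ contains both ends of an edge of $\delta(X)$. By Lemma~\ref{lemma:overlap}, each vertex lies in at most $D(D+1)Q'$ of the sets $U_e$. Each edge makes at most $(D+1)^2Q^2$ requests. This proves the first statement.

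The requests of $e$ have total weight $1$, so the second statement holds if $d(X)\ge K$. It is trivial if $d(X)=0$. Otherwise we may assume that $|X|\le q$, and the separated weight is at most $\pi_u(X)+\pi_v(X)\le2qD/Q=1/K$.
\end{proof}

\paragraph{The Algorithm.} We need low congestion overall, and also low congestion among the requests of each single edge. So we introduce one \emph{constraint} for each edge $e'$ and one for each pair of edges $(e,e')$. Suppose a request $j=(e,x,y)$ is served by a simple path $P$. For each $e'\in P$, it puts load $1/(\rho\Lambda)$ on the constraint $e'$ and load $K\pi_u(x)\pi_v(y)/\rho$ on the constraint $(e,e')$. Let $\ell_i(j,P)\in[0,1]$ denote its load on constraint $i$. Algorithm~\ref{alg:route} chooses the paths in the manner of online routing \cite{AAFPW97}. Each choice is a shortest path computation.

\begin{algorithm}[ht]
\caption{Serving the Requests}\label{alg:route}
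\begin{algorithmic}[1]
\State $w_i\gets1$ for every constraint $i$.
\For{each request $j=(e,x,y)$}
\State $P_j\gets$ a simple $x$-$y$ path $P$ minimizing $\sum_iw_i\ell_i(j,P)$.
\State $w_i\gets w_i\bigl(1+\ell_i(j,P_j)/2\bigr)$ for every constraint $i$.
\EndFor
\State \Return the paths $P_j$.
\end{algorithmic}
\end{algorithm}

\begin{claim}\label{claim:mwu}
Every edge lies on at most $\eta\Lambda$ of the paths $P_j$. For all edges $e$ and $e'$, the requests of $e$ whose paths use $e'$ have total weight at most $\eta/K$.
\end{claim}
\begin{proof}
For $j=(e,x,y)$, let $\bar\ell_i(j)$ be the expectation of $\ell_i(j,P)$ over $P\sim\Rcal_{xy}$. Fact~\ref{fact:routing} and Claim~\ref{claim:cuts} give $\sum_j\bar\ell_i(j)\le1$ for every constraint $i$.

Let $w_i^*$ be the final weights and $W^*$ their sum. The chosen path is no more expensive than a random one, and weights never decrease. So request $j$ raises the total weight by at most $\frac12\sum_iw_i^*\bar\ell_i(j)$. There are at most $2m^2$ constraints, and summing over $j$ gives $W^*\le2m^2+W^*/2$. Thus $W^*\le4m^2$.

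Since $1+z/2\ge2^{z/2}$ for $z\in[0,1]$, the total load on constraint $i$ is at most $2\log_2w_i^*\le4\log_2(2m)\le\eta/\rho$. Both statements follow.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemma:guards}]
For $e=uv$, let $\Gamma(e)$ consist of $N[B_u]$, $N[B_v]$ and all vertices on the paths that serve requests of $e$. By Lemma~\ref{lemma:overlap} and Claim~\ref{claim:mwu}, each vertex lies in at most $D(D+1)Q'+D\eta\Lambda$ guards. This is (G1).

Suppose that (G2) fails for $e=uv$ and $S$. After complementing $S$ if necessary, we have $u\in S$ and $v\in\bar S$. Every edge that touches $B_u\cup B_v$ has both ends in $\Gamma(e)$, and no $X\subseteq B_u\cup B_v$ has $d(S\triangle X)<d(S)$. So Lemma~\ref{lemma:spread} applies to $u$ and $S$, and also to $v$ and $\bar S$. The requests $(e,x,y)$ with $x\in S$ and $y\in\bar S$ therefore have total weight
\[
\pi_u(S)\,\pi_v(\bar S)\ge\frac1{4k^2}.
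\]
The path of each such request uses one of the at most $k$ edges of $\delta(S)$ inside $\Gamma(e)$. By Claim~\ref{claim:mwu}, their total weight is at most $k\eta/K=1/(8k^2)$, a contradiction.
\end{proof}

\subsection{General Graphs: Proof of Theorem~\ref{thm:hubs}}\label{sect:general}

Take the family $\Lcal$ of Fact~\ref{fact:tree} and put $b=\max\{\gamma K,\Delta\}$. A cluster $C$ is \emph{light} if $d(C)\le b$. In particular, $V$ and all singletons are light. The \emph{children} of a light cluster $C$ with $|C|>1$ are its maximal light proper subclusters. They partition $C$.

\paragraph{Classes.} As in constructions of mimicking networks \cite{CDK21,Liu20}, we use cut covering to compress a set with small boundary.

\begin{claim}\label{claim:classes}
For some integer $D=\poly(b)$ with $D\ge b$, each light cluster $C\ne V$ can be partitioned in polynomial time into at most $2D$ \emph{classes}, each with at most $D$ outgoing edges, so that the following holds. Every $S\subseteq V$ can be changed inside $C$, without increasing $d(S)$, so that it splits no class of $C$.
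\end{claim}
\begin{proof}
Let $J$ consist of $G[C]$ and the edges of $\delta(C)$, each of which now ends in a leaf of its own. Apply Fact~\ref{fact:cover} to the line graph of $J$, with $\delta(C)$ as the terminals. After adding $\delta(C)$ to the result, we have a set $R$ of at most $D$ edges. The classes are the components of $G[C]-R$. All edges leaving a class are in $R$, and there is at least one because $G$ is connected. This gives both bounds.

Given $S$, let $A$ be the set of leaves whose edge has its outer end in $S$, and let $B$ be the other leaves. The edges of $\delta(S)$ that touch $C$ disconnect $A$ from $B$ in $J$. By Fact~\ref{fact:cover}, some smallest edge set $Y$ that disconnects them is contained in $R$. Replace $S\cap C$ by the set of vertices of $C$ reachable from $A$ in $J-Y$. This is a union of classes, and now every cut edge that touches $C$ is in $Y$.
\end{proof}

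\paragraph{Torsos.} Let $C$ be light with $|C|>1$. Its \emph{torso} $H_C$ is obtained from $G$ by merging each class of each child of $C$ into a vertex, merging $V\setminus C$ into a vertex $o_C$ if $C\neq V$, and deleting loops. It is connected and has maximum degree at most $D$.

\begin{claim}\label{claim:torso}
The torso $H_C$ is $(q,K)$-unbreakable for $q=\lceil 2Db\rceil+1$.
\end{claim}
\begin{proof}
A cut of $H_C$ with fewer than $K$ edges corresponds to a set $S\subseteq V$ with $d(S)<K$. The members of $\Lcal_S$ have total boundary at most $\gamma K\le b$. Hence they are light and there are at most $b$ of them. Each member contains $C$, is disjoint from $C$, or lies inside a child of $C$.

Consider the children that contain no member of $\Lcal_S$. No member separates two vertices of their union, so this union lies on one side of $S$. The other side of the cut consists at most of $o_C$ and the classes of $b$ children.
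\end{proof}

\paragraph{The Hub Sets.} Apply Lemma~\ref{lemma:guards} to every torso, and write $\Gamma_C(e)$ for the guards in $H_C$. We put an edge $e$ into $Z(v)$ if there is a light cluster $C\ni v$ such that $e$ is an edge of $H_C$ and
\begin{center}
$\Gamma_C(e)$ contains $o_C$ or a class of the child of $C$ that contains $v$.
\end{center}
There are $O(\log n)$ choices of $C$, each with at most $2D+1$ such vertices of $H_C$. By (G1),
\[
|Z(v)|\le O(D\log n)\cdot\poly(D,q,K)=\poly(k,\Delta,\log n).
\]
The construction takes deterministic polynomial time.

\paragraph{Correctness.} Let $S$ and $T$ be as in Theorem~\ref{thm:hubs}. If $T=\emptyset$, take $S^*=\emptyset$. Otherwise let $S^*$ minimize $d(S^*)$ subject to $S^*\cap T=S\cap T$. The maximal light clusters that avoid $T$ are disjoint. By applying Claim~\ref{claim:classes} to each of them in turn, we may assume that $S^*$ splits none of their classes. The sets $S$ and $S^*$ cut the same edges inside $T$, so at most $k$ edges of $\delta(S^*)$ have an end outside $T$.

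It remains to show that every $e\in\delta(S^*)$ belongs to $Z(T)$. Let $C$ be the smallest light cluster that meets $T$ and contains both ends of $e$. Call a vertex of $H_C$ \emph{clean} if it is a class of a child that avoids $T$. Such a child is a maximal light cluster avoiding $T$, so $S^*$ splits no clean vertex. If both ends of $e$ lie in one child, then that child avoids $T$ by the choice of $C$, and the ends lie in different classes. Thus $e$ is an edge of $H_C$.

Suppose that all vertices of $\Gamma_C(e)$ are clean. Let $\hat S$ be the set of clean vertices contained in $S^*$. An edge with both ends in $\Gamma_C(e)$ is cut by $\hat S$ exactly when it is cut by $S^*$. There are at most $k$ such cut edges, and $e$ is one of them. By (G2), some $X$ with $N[X]\subseteq\Gamma_C(e)$ satisfies $d(\hat S\triangle X)<d(\hat S)$ in $H_C$. Move each class in $X$ to the opposite side of $S^*$. This affects only edges with both ends in $\Gamma_C(e)$, so it lowers $d(S^*)$ by the same amount. No vertex of $T$ moves, which contradicts the choice of $S^*$.

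Hence $\Gamma_C(e)$ contains $o_C$ or a class of a child that meets $T$. In either case $e\in Z(v)$ for some $v\in T\cap C$. This proves Theorem~\ref{thm:hubs}.

\section{Vertex Cuts under Vertex Failures}\label{sect:vertex}

Let $\kappa_G(s,t)$ be the largest number of internally vertex-disjoint $s$-$t$ paths in $G$.

\begin{theorem}\label{thm:vertex}
For all $f$ and $k$, every graph has vertex labels of $\poly(f,k,\log n)$ bits such that, for all $F\subseteq V$ with $|F|\le f$ and all distinct $s,t\notin F$, the labels of $s$, $t$ and $F$ determine $\min\{k,\kappa_{G-F}(s,t)\}$.
\end{theorem}

Subdivide every edge, so that $s$ and $t$ are not adjacent, and put $r=f+k$. A \emph{separation} is a map $V\to\{-,0,+\}$ such that no edge joins a minus vertex to a plus vertex. Its \emph{order} is the number of zero vertices. For a partial map $\tau$, let $\mu(\tau)$ be the least order of a separation that extends $\tau$, or $\infty$ if there is none. Let $\tau_0$ send $s$ to $-$, $t$ to $+$, and $F$ to $0$. By Menger's theorem $\kappa_{G-F}(s,t)=\mu(\tau_0)-|F|$, so it suffices to find $\min\{r,\mu(\tau_0)\}$.

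A set $W\subseteq V$ is \emph{$q$-solid} if every separation of order at most $r$ has at most $q$ non-plus vertices in $W$ or at most $q$ non-minus vertices in $W$. This is the usual vertex version of unbreakability. We first label a single solid set, and then combine such labels along a tree decomposition.

\subsection{Labels for a Solid Set}

\begin{lemma}\label{lemma:solid}
The vertices of a $q$-solid set $W$ have labels of $\poly(q,r,\log n)$ bits such that, for every $U\subseteq W$ and every $\tau:U\to\{-,0,+\}$, the labels of $U$ determine $\min\{r,\mu(\tau)\}$.
\end{lemma}
\begin{proof}
\emph{From separations to paths.} Give each vertex $x$ its own $r$ new \emph{sources} and $r$ new \emph{sinks}. Let $I(x)$ consist of $x$ and its sources, and $O(x)$ of $x$ and its sinks. Form a digraph $\vec G$ with an arc from every member of $I(x)$ to every member of $O(y)$ whenever $x$ and $y$ are adjacent. Number its vertices $1,\dots,n'$. Two sets of size $j$ are \emph{linked} if $j$ vertex-disjoint paths, possibly trivial, lead from the first to the second.

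Let $X_\tau$ consist of the zero vertices of $\tau$ and the sources of its minus vertices. Let $Y_\tau$ consist of the zero vertices and the sinks of the plus vertices. The zero set of any separation that extends $\tau$ meets all $X_\tau$-$Y_\tau$ paths. Conversely, let $C$ be a smallest set that meets all these paths, and suppose $|C|<r$. It contains the zero vertices of $\tau$. It avoids $I(x)$ for each minus vertex $x$, since a path that meets $C$ only in one member of $I(x)$ could be restarted from a source of $x$ outside $C$. Likewise it avoids $O(y)$ for each plus vertex $y$. The other sources and sinks lie on none of these paths. So $C$ is the zero set of a separation that extends $\tau$.

By Menger's theorem, $\min\{r,\mu(\tau)\}$ is therefore the largest $j\le r$ for which some $j$-subsets of $X_\tau$ and $Y_\tau$ are linked. It remains to decide whether given sets $X\subseteq I(U)$ and $Y\subseteq O(U)$ with $1\le |X|=|Y|\le r$ are linked.

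\smallskip
\emph{The labels.} Let $A$ be the adjacency matrix of $\vec G$ with a separate variable for each arc, and let $M=(\mathrm{Id}-A)^{-1}$. Over any field, $\det M[X,Y]$ is nonzero exactly when $X$ and $Y$ are linked. This is the classical representation of gammoids \cite{Mas72}. By Jacobi's identity, this minor is a polynomial of degree at most $n'$ divided by $\det(\mathrm{Id}-A)$.

Put $q'=q(r+1)$ and $\ell=q'+r$, and let $\F$ be a large enough prime field of size $(n')^{O(\ell)}$. By the Schwartz--Zippel lemma, we can substitute elements of $\F$ for the variables so that $M$ exists and the equivalence holds whenever $|X|=|Y|\le r$. Let $a_x\in\F^{n'}$ be row $x$ of $M$ with the entries outside $O(W)$ set to zero. Let $b_y$ be column $y$ with the entries outside $I(W)$ set to zero.

For $\omega\in\F$, define the linear map $\sk(z)=\bigl(\sum_i z_i\omega^{ij}\bigr)_{j=1}^{\ell}$. On any fixed subspace of dimension at most $\ell$, it is injective for all but at most $n'\ell^2$ values of $\omega$ \cite{GR08}. Choose $\omega$ so that it is injective on every subspace spanned by at most $r$ of the vectors $a_x,b_y$ and at most $q'$ unit vectors. There are only $(n')^{O(\ell)}$ such subspaces. The label of $w\in W$ stores $n'$, $|\F|$, $\omega$, the numbers of the vertices in $I(w)\cup O(w)$, and the sketches $\sk(a_x)$ for $x\in I(w)$ and $\sk(b_y)$ for $y\in O(w)$.

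\smallskip
\emph{The test.} We claim that $X$ and $Y$ are not linked if and only if there are coefficients $c$, not all zero, and a vector $z$ with at most $q'$ nonzero entries such that
\begin{equation}\label{eq:test}
\sum_{x\in X}c_x\sk(a_x)=\sk(z)\ \text{ and }\ z|_Y=0,\qquad\text{or}\qquad
\sum_{y\in Y}c_y\sk(b_y)=\sk(z)\ \text{ and }\ z|_X=0.
\end{equation}
This condition can be checked from the labels by exhaustive search. If it holds, then by the choice of $\omega$ the same equation holds without $\sk$. So $M[X,Y]$ is singular, and $X$ and $Y$ are not linked.

Conversely, let $C$ meet all $X$-$Y$ paths, with $|C|<|X|$. In $\vec G-C$, let $R^-$ be the set of vertices reachable from $X\setminus C$, and let $R^+$ be the set of vertices that can reach $Y\setminus C$. These sets are disjoint. Mark $R^-\cap V$ minus, $C\cap V$ zero, and the rest of $V$ plus. This is a separation of order less than $r$.

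Suppose that $W$ has at most $q$ non-plus vertices. If $R^-$ meets $O(y)$, then $y\in R^-\cup C$, because all members of $O(y)$ have the same in-neighbors and $X$ contains no sink. Hence $|R^-\cap O(W)|\le q'$. The set $C$ meets all paths from $X$ to $O(W)\setminus R^-$, so the rows of $M[X,O(W)\setminus R^-]$ are dependent. A dependence $c$ gives a vector $z=\sum_xc_xa_x$ supported on $R^-\cap O(W)$, which is disjoint from $Y$. This is the first alternative in \eqref{eq:test}. Otherwise $W$ has at most $q$ non-minus vertices, and the same argument with $R^+$ and columns gives the second.
\end{proof}

\subsection{Combining the Labels: Proof of Theorem~\ref{thm:vertex}}

In a tree decomposition, the \emph{adhesion} of a tree edge is the intersection of its two bags. Cygan et al.\ \cite{CKL21} showed that every graph has a tree decomposition with $O(n)$ nodes, adhesions of size at most $r$, and $\poly(r)$-solid bags.

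We reduce the depth in the standard way. Given a subtree with at most three outgoing edges, select its centroid if there are at most two, and otherwise the median of their three inner ends. Make the selected node a root, add the adhesions of the outgoing edges to its bag, and recurse on the remaining components. These again have at most three outgoing edges, and sizes halve every two steps. The new decomposition has depth $O(\log n)$ and adhesions of size at most $3r$. Each bag $W_i$ has gained at most $3r$ vertices, so it is still $\poly(r)$-solid.

\paragraph{The Labels.} Apply Lemma~\ref{lemma:solid} to every bag. For each vertex $v$, choose a node $i(v)$ whose bag contains $v$. The label of $v$ stores the path from the root to $i(v)$ and the label of $v$ in $W_{i(v)}$. For each edge $ij$ of this path, it also stores the vertices of $W_i\cap W_j$ with their labels in both bags. This takes $\poly(r,\log n)$ bits.

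\paragraph{Correctness.} Given a query, let $\Tcal$ be the union of the stored paths. Let $U$ consist of $s$, $t$, $F$ and the adhesions of the edges of $\Tcal$. For a node $i$ of $\Tcal$, each $u\in U\cap W_i$ either lies in the adhesion of an edge of $\Tcal$ at $i$, or is a query vertex with $i(u)=i$. So we hold its label in $W_i$. For every $\tau:U\to\{-,0,+\}$, we can therefore evaluate $\min\{r,\mu(\cdot)\}$ on the restriction of $\tau$ to any bag or adhesion of $\Tcal$.

Let $V_1$ and $V_2$ be the unions of the bags on the two sides of an edge of the decomposition. Two separations that agree on $V_1\cap V_2$ can exchange their values on $V_1$, and this preserves the sum of their orders. Hence every partial map $\sigma$ whose domain contains $V_1\cap V_2$ satisfies
\[
\mu(\sigma)+\mu(\sigma|_{V_1\cap V_2})=\mu(\sigma|_{V_1})+\mu(\sigma|_{V_2}).
\]
If $\mu(\tau|_{W_i})\ge r$ for some node $i$ of $\Tcal$, then $\mu(\tau)\ge r$. Otherwise we apply this identity while removing the leaves of $\Tcal$ one at a time, and obtain
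\[
\mu(\tau)=\sum_{i\in V(\Tcal)}\mu(\tau|_{W_i})-\sum_{ij\in E(\Tcal)}\mu(\tau|_{W_i\cap W_j}).
\]
Every term on the right is less than $r$, so it is known exactly. Thus the labels determine $\min\{r,\mu(\tau)\}$ for every $\tau$ on $U$. The minimum over all $\tau$ that extend $\tau_0$ is $\min\{r,\mu(\tau_0)\}$. This proves Theorem~\ref{thm:vertex}.

\section*{AI Disclosure}

The results and text of this paper were produced by an AI model, Claude. The proofs have not been checked by a human reader or a proof assistant.

\begin{thebibliography}{WFHMR17}
\small

\bibitem[AAFPW97]{AAFPW97} J.~Aspnes, Y.~Azar, A.~Fiat, S.~Plotkin, and O.~Waarts. On-line routing of virtual circuits with applications to load balancing and machine scheduling. \emph{J. ACM}, 1997.

\bibitem[ACPPS25]{ACPPS25} M.~Ahi, K.~Choudhary, S.~Pande, Pushpraj, and L.~Saggi. Maximum-flow and minimum-cut sensitivity oracles for directed graphs. arXiv:2512.00153, 2025.

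\bibitem[AR98]{AR98} Y.~Aumann and Y.~Rabani. An $O(\log k)$ approximate min-cut max-flow theorem and approximation algorithm. \emph{SIAM J. Comput.}, 1998.

\bibitem[BBP22]{BBP22} S.~Baswana, K.~Bhanja, and A.~Pandey. Minimum+1 $(s,t)$-cuts and dual edge sensitivity oracle. In \emph{ICALP}, 2022.

\bibitem[BKR03]{BKR03} M.~Bienkowski, M.~Korzeniowski, and H.~R\"acke. A practical algorithm for constructing oblivious routing schemes. In \emph{SPAA}, 2003.

\bibitem[BP22]{BP22} S.~Baswana and A.~Pandey. Sensitivity oracles for all-pairs mincuts. In \emph{SODA}, 2022.

\bibitem[BPP26]{BPP26} K.~Bhanja, M.~Parter, and A.~Petruschka. Space-optimal sensitivity oracles for single-source mincuts. arXiv:2607.00894, 2026.

\bibitem[CDK+21]{CDK21} P.~Chalermsook, S.~Das, Y.~Kook, B.~Laekhanukit, Y.~P. Liu, R.~Peng, M.~Sellke, and D.~Vaz. Vertex sparsification for edge connectivity. In \emph{SODA}, 2021.

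\bibitem[CKL+21]{CKL21} M.~Cygan, P.~Komosa, D.~Lokshtanov, M.~Pilipczuk, M.~Pilipczuk, S.~Saurabh, and M.~Wahlstr\"om. Randomized contractions meet lean decompositions. \emph{ACM Trans. Algorithms}, 2021.

\bibitem[DP21]{DP21} M.~Dory and M.~Parter. Fault-tolerant labeling and compact routing schemes. In \emph{PODC}, 2021.

\bibitem[FWY20]{FWY20} K.~Fountoulakis, D.~Wang, and S.~Yang. $p$-norm flow diffusion for local graph clustering. In \emph{ICML}, 2020.

\bibitem[GR08]{GR08} A.~Gabizon and R.~Raz. Deterministic extractors for affine sources over large fields. \emph{Combinatorica}, 2008.

\bibitem[HHR03]{HHR03} C.~Harrelson, K.~Hildrum, and S.~Rao. A polynomial-time tree decomposition to minimize congestion. In \emph{SPAA}, 2003.

\bibitem[HI01]{HI01} G.~Huisken and T.~Ilmanen. The inverse mean curvature flow and the Riemannian Penrose inequality. \emph{J. Differential Geom.}, 2001.

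\bibitem[HLRS26]{HLRS26} B.~Haeupler, Y.~Long, A.~Roeyskoe, and T.~Saranurak. A constant-approximation distance labeling scheme under polynomially many edge failures. arXiv:2604.01829, 2026.

\bibitem[IEWM23]{IEWM23} T.~Izumi, Y.~Emek, T.~Wadayama, and T.~Masuzawa. Deterministic fault-tolerant connectivity labeling scheme. In \emph{PODC}, 2023.

\bibitem[IN12]{IN12} R.~Izsak and Z.~Nutov. A note on labeling schemes for graph connectivity. \emph{Inf. Process. Lett.}, 2012.

\bibitem[JS21]{JS21} W.~Jin and X.~Sun. Fully dynamic $s$-$t$ edge connectivity in subpolynomial time. In \emph{FOCS}, 2021.

\bibitem[KK26]{KK26} T.~Koana and S.~Kumabe. A deterministic polynomial kernel for odd cycle transversal. arXiv:2609.29141, 2026.

\bibitem[KKKP04]{KKKP04} M.~Katz, N.~A. Katz, A.~Korman, and D.~Peleg. Labeling schemes for flow and connectivity. \emph{SIAM J. Comput.}, 2004.

\bibitem[Kna26]{Kna26} K.~Knauer. Logarithmic basis number of graphs and regular matroids. arXiv:2609.02080, 2026.

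\bibitem[KW20]{KW20} S.~Kratsch and M.~Wahlstr\"om. Representative sets and irrelevant vertices: New tools for kernelization. \emph{J. ACM}, 2020.

\bibitem[Liu20]{Liu20} Y.~P. Liu. Vertex sparsification for edge connectivity in polynomial time. arXiv:2011.15101, 2020.

\bibitem[LLR95]{LLR95} N.~Linial, E.~London, and Y.~Rabinovich. The geometry of graphs and some of its algorithmic applications. \emph{Combinatorica}, 1995.

\bibitem[Lon26]{Lon26} Y.~Long. Vertex-failure distance oracles and labeling schemes: Compact and constant-approximate. arXiv:2610.02016, 2026.

\bibitem[LPS25]{LPS25} Y.~Long, S.~Pettie, and T.~Saranurak. Connectivity labeling schemes for edge and vertex faults via expander hierarchies. In \emph{SODA}, 2025.

\bibitem[LPS26]{LPS26} Y.~Long, S.~Pettie, and T.~Saranurak. Deterministic edge-fault-tolerant connectivity labeling schemes with nearly optimal label size. arXiv:2609.09031, 2026.

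\bibitem[Mas72]{Mas72} J.~H. Mason. On a class of matroids arising from paths in graphs. \emph{Proc. London Math. Soc.}, 1972.

\bibitem[PPP24]{PPP24} M.~Parter, A.~Petruschka, and S.~Pettie. Connectivity labeling and routing with multiple vertex failures. In \emph{STOC}, 2024.

\bibitem[PSY22]{PSY22} S.~Pettie, T.~Saranurak, and L.~Yin. Optimal vertex connectivity oracles. In \emph{STOC}, 2022.

\bibitem[PY19]{PY19} M.~Parter and E.~Yogev. Low congestion cycle covers and their applications. In \emph{SODA}, 2019.

\bibitem[R\"ac08]{Rac08} H.~R\"acke. Optimal hierarchical decompositions for congestion minimization in networks. In \emph{STOC}, 2008.

\bibitem[WFHMR17]{WFHMR17} D.~Wang, K.~Fountoulakis, M.~Henzinger, M.~W. Mahoney, and S.~Rao. Capacity releasing diffusion for speed and locality. In \emph{ICML}, 2017.

\end{thebibliography}

\end{document}
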